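\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,a4}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newcommand{\Pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\square$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ka}{\kappa}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}
\newcommand{\bW}{\overline{W}}
\newcommand{\bY}{\overline{Y}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}
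\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Quasi-long-range positional order in a rotation invariant\\ 2D crystal with dislocations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Thermal fluctuations destroy the positional order of a two-dimensional crystal, since displacements over a distance $r$ are at least of order $\sqrt{\log r}$. It has long been predicted that at low temperature nothing worse happens, although dislocations are present at positive density. We prove this for a continuum crystal whose energy is geometrically nonlinear and exactly invariant under Euclidean motions. The dislocations may form arbitrary patterns, including the boundaries of rotated grains. If the bulk modulus is small compared to the shear modulus and the core energy is large, then at low temperature the orientation has long-range order, and the structure factor has mass at least of order $r^{-C/\be}$ within distance $1/r$ of the Bragg ring.
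\end{abstract}

\section{Introduction}

A two-dimensional solid is expected to combine long-range orientational order with positional correlations that decay like a small power of the distance. For the harmonic crystal this goes back to R.~Peierls \cite{P}, B.~Jancovici \cite{Ja} and N.D.~Mermin \cite{M}. A real crystal also contains dislocations. According to J.M.~Kosterlitz and D.J.~Thouless \cite{KT}, D.R.~Nelson and B.I.~Halperin \cite{NH} and A.P.~Young \cite{Y}, these stay bound at low temperature, so that the harmonic picture survives. We refer to \cite{BK} for simulations and to \cite{ZW} for a recent review.

The part of this picture that limits the order is well understood. J.~Fr\"ohlich and C.-E.~Pfister \cite{FP} and T.~Richthammer \cite{Ri} excluded positional long-range order. M.~Fiedler and T.~Richthammer \cite{FR} showed for very general Gibbsian particle systems that displacements in a box of size $n$ are at least of order $\sqrt{\log n}$. They point out that this is believed to be the true order, and that the existence of a lattice-like structure is an open problem.

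Much less is known in this converse direction. Orientational order in the plane was proved by F.~Merkl and S.~Rolles \cite{MR}, by M.~Heydenreich, F.~Merkl and S.~Rolles \cite{HMR} and by A.~Ga\'al \cite{Ga}, for models in which dislocations cannot occur. Dislocations are included in the work of R.~Bauerschmidt et al.\ \cite{Bea} and of A.~Giuliani and F.~Theil \cite{GT}. Their results concern three dimensions and linearized elasticity, where the elastic field is Gaussian and can be integrated out. In two dimensions the classical result is the Kosterlitz--Thouless phase of the XY model, due to J.~Fr\"ohlich and T.~Spencer \cite{FS}. Extensions such as the recent \cite{GM} use correlation inequalities, which are not available for crystals.

In this article we prove both kinds of order for a planar crystal with the following features:
\begin{itemize}
\item The energy is local and exactly invariant under translations and rotations. In particular it is neither quadratic nor convex.
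\item Dislocations occur in arbitrary number and position, subject only to a hard core. They may form grain boundaries, across which the crystal rotates by a large angle.
\item The Hamiltonian is fixed, and the result holds at all sufficiently low temperatures, uniformly in the volume.
\end{itemize}
The model is the continuum elasticity theory behind \cite{KT,NH,Y}, without the linearization. It is not a system of atoms with a pair potential, and we need the bulk modulus to be small compared to the shear modulus. We therefore do not settle the question of \cite{FR} for the particle systems considered there, such as hard disks.

The proof has the following ingredients:
\begin{itemize}
\item Up to a null Lagrangian the energy is convex. So once the dislocations are fixed, the Gibbs measure is log-concave, however much the crystal is rotated. The energy is of the type introduced by F.~John \cite{Jo}.
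\item We compare the free energy of an arbitrary dislocation pattern with the integral of the homogeneous free energy density. The error is bounded for each square of a Whitney decomposition of the region between the dislocations. This precision is needed, because the force that binds dislocations is only logarithmic.
\item Isolated neutral clusters are removed scale by scale. They are replaced by small local terms in the energy, which preserve both log-concavity and rotation invariance.
\item In the resulting model without dislocations, the Poincar\'e inequality gives a differential inequality for the structure factor, and hence the power law.
\end{itemize}
The third step follows the spirit of \cite{FS} and of the renormalization group methods in \cite{BY,DH,Ba}, with a counting argument as in \cite{Gc}. The second step combines the scale interpolation of \cite{Po} with couplings of Langevin dynamics as in \cite{FuS}. The use of singular integrals at small elliptic contrast is familiar from \cite{CS}.

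The setting and the result are given in Section \ref{S2}. Section \ref{S3} contains the main line of the proof, and the lemmas stated there are proved in Section \ref{S4}.

\section{Setting and result}\label{S2}

\subsection{Configurations}

We identify $\R^2$ with $\C$ and work on the torus $\T_L:=\C/(L\Z+iL\Z)$. Let $\Gamma:=\Z+e^{i\pi/3}\Z$ be the triangular lattice, and let $m$ be a smooth radial probability density supported in the unit disc. Discs are denoted by $B(x,r)$.

A crystal is described by its material coordinate $\theta(x)\in\C/\Gamma$, and one should think of the atoms as sitting where $\theta=0$. The perfect crystals are $\theta(z)=e^{i\alpha}z+\text{const}$. We write $D\theta:=(\partial\theta,\bar\partial\theta)$. A field is a map $a=(w,v):\T_L\to\C^2$, identified with the form $w\,dz+v\,d\bar z$, so that
$$
\curl a=2i(\bar\partial w-\partial v).
$$
We use the real scalar product $\langle a,a'\rangle:=\Re\int(w\bar w'+v\bar v')$ with norm $\|.\|$. By $\Pi$ we denote the orthogonal projection onto the gradients $Du$ of functions $u:\T_L\to\C$.

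\begin{Def}
A dislocation is a pair $(x,b)$ of a position $x\in\T_L$ and a Burgers vector $b\in\Gamma$ with $|b|=1$. Consider dislocations $(x_j,b_j)$, $1\le j\le N$, with mutual distances at least $4$ and $\sum_jb_j=0$. A smooth field $a$ is admissible for them if $\curl a=\sum_jb_j\,m(.-x_j)$, and if its integral along every loop that avoids the cores $B(x_j,1)$ lies in $\Gamma$. A class $\si$ is an equivalence class of admissible fields modulo gradients.
\end{Def}
The classes of a given set of dislocations differ by their two periods around the torus. Subtracting a suitable gradient shows that every class contains exactly one field of the form
$$
a_\si=(h,v_0)\quad\text{with $v_0$ constant}.
$$
The function $h$ is holomorphic outside the cores.

\subsection{Gibbs measures}

Let $n:\C\to\R$ be smooth and radial, with $n(u)=|u|$ for $|u|\ge\frac14$ and $0\le n\le\frac14$ elsewhere. For $\ka\in(0,1)$ and a core energy $E>0$ the Hamiltonian is
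$$
Q(a)+V(a)+EN,\quad\text{where}\quad Q(a):=(1-\ka)\|v\|^2+\ka\|w\|^2,\quad V(a):=-2\ka\int n(m*w).
$$
Apart from the smoothing and an additive constant, $Q+V$ equals
$$
\int(1-\ka)|\bar\partial\theta|^2+\ka(|\partial\theta|-1)^2 .
$$
The two terms penalize shear and compression. Their sum is comparable to the squared distance of $\nabla\theta$ from $SO(2)$. The energy density is invariant under translations, under the rotations $\theta\mapsto\theta(e^{i\alpha}.)$ of space, and under the rotation $\theta\mapsto e^{i\pi/3}\theta$ of the lattice. On constant fields these rotations act by
\begin{equation}\label{rot}
(w,v)\mapsto(e^{i\alpha}w,e^{-i\alpha}v)\quad\text{and}\quad(w,v)\mapsto e^{i\pi/3}(w,v).
\end{equation}

Since $\|\partial u\|=\|\bar\partial u\|$ on the torus, $Q(Du)=\frac12\|Du\|^2$. So the natural reference measure on gradients is the centered Gaussian field $G$ with covariance $\Pi$, i.e.\ the gradient of a Gaussian free field. We write $Q(.,.)$ for the bilinear form of $Q$.

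\begin{Def}
Let $\be>0$. Give the dislocations the measure $\frac1{N!}dx_1\dots dx_N$, with counting measure for $N$, for the Burgers vectors and for the class $\si$, and give $G$ its Gaussian law. The Gibbs measure $\mu_L$ is the law of the dislocations and of $a:=a_\si+\be^{-1/2}G$ under the normalized weight
$$
\exp\Big(-\be\big(Q(a_\si)+2Q(a_\si,\be^{-1/2}G)+V(a)+EN\big)\Big).
$$
Outside the cores $\theta$ is the primitive of $a$ modulo $\Gamma$, with a uniformly distributed additive constant.
\end{Def}
By the Cameron--Martin formula, any other field of the class may be used in place of $a_\si$. The normalizing constant is finite by Lemma \ref{Lclass} below.

\subsection{Result}

Let $g$ be a shortest nonzero vector with $g\cdot\Gamma\subset2\pi\Z$. Let $o:\C\to\C$ be smooth, with $|o|\le1$ and $o(u)=(u/|u|)^6$ for $|u|\ge\frac12$. The orientational and the positional order parameter are
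$$
O^{\rm or}_x:=o(m*w(x)),\qquad O^{\rm pos}_x:=e^{ig\cdot(m*\theta)(x)}\,1_{\{\text{no dislocation in }B(x,2)\}} .
$$
The latter represents the first harmonic of the particle density. Its structure factor is the measure $S_L$ on $\frac{2\pi}L\Z^2$ defined by
$$
\mu_L\big(O^{\rm pos}_x\,\overline{O^{\rm pos}_0}\big)=\int e^{iq\cdot x}S_L(dq).
$$

\begin{Thm}\label{Thm1}
There are $\ka_0,C>0$ such that for every $\ka\in(0,\ka_0]$ there are $E_0,\be_0>0$ with the following properties for all $E\ge E_0$ and $\be\ge\be_0$:
\begin{enumerate}[\upshape(T1)]
\item $\displaystyle\liminf_{L\to\infty}\ \inf_{x\in\T_L}\Re\,\mu_L\big(O^{\rm or}_x\,\overline{O^{\rm or}_0}\big)\ge1-C/\be$.
\item There is a $q_*$ with $|q_*-|g||\le C\be^{-1/2}$ such that for all $r\ge1$
$$
\liminf_{L\to\infty}S_L\Big(\Big\{q:\big||q|-q_*\big|\le\frac1r\Big\}\Big)\ge\frac18\,r^{-C/\be}.
$$
\end{enumerate}
\end{Thm}
By (T1) the continuous rotational symmetry is spontaneously broken. Property (T2) is quasi-long-range positional order. Since the orientation of the crystal is random under $\mu_L$, its Bragg peaks are spread over a ring. In a liquid or hexatic phase, where the structure factor has a bounded density, the mass in (T2) would be $O(1/r)$. The bound $r^{-C/\be}$ is what Gaussian displacements with variance of order $\be^{-1}\log r$ produce. In this sense the order $\sqrt{\log r}$ from \cite{FR} is not exceeded.

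In terms of correlations the result reads as follows. The exponent $\frac12$ is the effect of averaging over the orientation.

\begin{Cor}\label{Cor1}
In the setting of Theorem \ref{Thm1} we have for every $\eta>C/\be$
$$
\limsup_{L\to\infty}\ \sup_{x\in\T_L}\,(1+|x|)^{\frac12+\eta}\,\big|\mu_L\big(O^{\rm pos}_x\,\overline{O^{\rm pos}_0}\big)\big|=\infty .
$$
\end{Cor}

\section{Proof of the result}\label{S3}

\subsection{Proof of Theorem \ref{Thm1}}

Throughout, $c,C>0$ denote constants that depend only on fixed functions such as $m,n,o$. We first choose $\ka$ small, then a length $r_0$ large, then $E_0$ large, and finally $\be_0$ large. We set
$$
\la:=\sqrt\be,\quad K:=\ka^{3/2}\be,\quad r_{k+1}:=r_k^{6/5},\quad R_k:=r_k^{11/10},\quad t_k:=\la R_k^{1/100}.
$$
In particular $r_0\ge1/\ka$, $r_{k+1}\ge100R_k$, $\ka^2\be\ge1$, and $K$ exceeds any given constant. From now on all fields are multiplied by $\la$. The Burgers vectors then have length $\la$, and $\be V$ becomes
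$$
U_0(a):=-2\ka\be\int n(m*w/\la).
$$
We write
$$
\int_\si F\,e^{-Q}:=\E\big[F(a_\si+G)\,e^{-Q(a_\si)-2Q(a_\si,G)}\big].
$$
In estimates we also allow classes whose two periods are arbitrary complex numbers.

\paragraph{Potentials.}
Removing dislocations will change $U_0$ within the following family.

\begin{Def}\label{Dreg}
A potential of level $k$ is a functional
$$
U_k(a)=U_0(a)-\sum_{j=1}^k\int p_j(a(x+.))\,dx .
$$
Here $p_j$ is a real function of the field in $B(0,r_j)$ that is invariant under the rotations of space and of the lattice. Moreover $p_j$ and its first three derivatives, as multilinear forms on $L^{4/3}(B(0,r_j))$, are bounded by $r_j^{-K}$.
\end{Def}
The functionals we construct depend on the rough part of a field only through Hilbert--Schmidt operators, such as convolution with $m$. They are thus a.s.\ defined on fields of the form `function plus Gaussian gradient with covariance at most $\Pi$'. These are the only fields that occur, and derivatives refer to the function part.

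For a potential of level $k$, $L\ge100r_k$ and a constant field $A=(w,v)\in\C^2$ let
$$
\varphi_L(A):=-L^{-2}\log\E\,e^{-U_k(A+G)} .
$$

\begin{Lem}\label{Lfree}
There are a function $f$ and a $\rho=\rho_k$ with $|\rho-\la|\le C$ such that
\begin{gather}
\big|\ka|w|^2+\varphi_L(A)-f(A)\big|\le C\ka^2\be L^{-2},\label{f1}\\
c\ka(|w|-\rho)^2-C\ka|v|^2\le f(A)-f_*\le C\ka\dist(A,\cO_k)^2,\label{f2}
\end{gather}
where $f_*:=f(\rho,0)$ and $\cO_k:=\{(w,0):|w|=\rho\}$. If $\rho_j$ belongs to the truncation $U_j$ of $U_k$, then $|\rho_j-\rho_k|\le r_j^{-2}$.
\end{Lem}

\paragraph{The weight of a class.}
We need to measure how strongly the crystal is strained around a disc $B=B(x,R)$, where $R=R_j$. Suppose that $a$ is the gradient of a single-valued function on the annulus $\cA_{j,x}:=B\setminus B(x,R/2)$. Let $Ha$ be the gradient of the harmonic function on $B$ with the same values on $\partial B$. We set
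\begin{gather*}
\omega(z):=\Big(\frac{1+R-|z-x|}R\Big)^{0.99}\Big(\frac{r_j+|z-x|}R\Big)^{-1.99},\qquad\|F\|_\omega^2:=\int_{B(x,R-1)}\omega|F|^2,\\
\Phi_{j,x}(a):=\min_{A\in\cO_j}\|Ha-A\|_\omega,\qquad\chi_{j,x}:=\chi(\Phi_{j,x}^2/t_j^2).
\end{gather*}
Here $\chi$ is a smooth cutoff that equals $1$ on $[0,1]$ and $0$ on $[4,\infty)$. We have $\|Ha\|_{L^2(B)}\le C\|a\|_{L^2(\cA_{j,x})}$, so the mean value property gives
\begin{equation}\label{H}
|Ha(z)|\le\frac{C\|a\|_{L^2(\cA_{j,x})}}{R-|z-x|}\quad\text{and}\quad\|Ha\|_\omega\le C\|a\|_{L^2(\cA_{j,x})}.
\end{equation}
The function $\Phi_{j,x}^2$ is a quadratic form plus a multiple of the squared distance of the $\omega$-mean of $Ha$ from $\cO_j$. It is therefore smooth on the support of $\chi_{j,x}$. The first three derivatives of $\chi_{j,x}$ with respect to gradients in $L^{4/3}$ are bounded by $(\be R)^C$.

For a class with $N$ dislocations let $d(x)$ be the distance of $x$ from the dislocations, truncated to the interval $[1,L/10]$. Up to a constant, $\cN:=\int d^{-2}$ is the number of Whitney squares. The following is our main estimate.

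\begin{Lem}\label{Lclass}
Let $U_k$ be a potential of level $k$, $L\ge100r_k$ and $a_\si=(h,v_0)$. Let $\cA_{j_i,x_i}$, $j_i<k$, be disjoint annuli. Suppose that each has distance at least $R_{j_i}/4$ from the dislocations and encloses a total Burgers vector zero. Then
\begin{align*}
\int_\si e^{-Q-U_k}\prod_i1_{\{\Phi_{j_i,x_i}\ge t_{j_i}/2\}}\le\exp\Big(&-L^2f_*-c\ka\big\||h|-\rho\big\|^2-\tfrac12L^2|v_0|^2\\
&-c\ka^2\sum_it_{j_i}^2+C\ka^2\be\cN+C\be N\Big).
\end{align*}
\end{Lem}
An isolated dislocation contributes about $\ka\be$ to the second term on each dyadic scale, while its error is of order $\ka^2\be$ per scale. The exponent $K$ was chosen between these two.

\paragraph{Removing neutral clusters.}
Let $O$ be one of the two order parameters. We expand $Z_L\,\mu_L(O_x\bar O_y)$, where $Z_L$ is the partition function, and we call $x$ and $y$ the sources. Omitting the sources gives the expansion of $Z_L$.

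A configuration $X$ of level $k$ consists of dislocations, which have level $0$, and of marks. A mark has a position, a level $j\in\{1,\dots,k\}$ and a sign. Let $dX$ be the Lebesgue--Poisson measure, with counting measure for the labels. Let $X_{\le j}$ consist of the points of level at most $j$.

The effective sources at level $k$ are $x$ and $y$ if $|x-y|>r_k/2$, and only $x$ otherwise. We join the points of $X$ and the sources whenever their distance is at most $2r_k$. A component is called \emph{small} if its Burgers vectors add up to zero and one of the following holds:
\begin{itemize}
\item It contains no source and has diameter at most $r_k$. Its center is then its barycenter.
\item It contains exactly one effective source and lies within distance $r_k$ of it. Its center is then this source.
\end{itemize}
The \emph{sites} of $X$ are the centers of the small components together with all points of the other components. A small component is \emph{isolated} if its center has distance more than $10R_k$ from all other sites.

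We construct potentials $U_k$ and weights $W_k(X,\theta)$ recursively. The weight $W_k$ will be a product over the components, and each factor will depend on $\theta$ only within distance $r_k$ of its component. We let $W_0$ be the product of $e^{-\be EN}$, the hard core condition and $O_x\bar O_y$.

Suppose that $U_k$ and $W_k$ are given. Let $S$ be a small component with center $z$ and $N$ dislocations. In Section \ref{Sexp} we construct a smooth field $\alpha_S$ with the curl prescribed by these dislocations, such that
\begin{equation}\label{alpha}
\operatorname{supp}\alpha_S\subset B(z,2r_k),\qquad|\alpha_S|\le C\la N,\qquad\|\alpha_S\|\le C\la N\sqrt{\log r_k}.
\end{equation}
For a field $a$ that is curl-free in $B(z,2R_k)$, the relative weight of inserting $S$ is
$$
Y_S:=W_k(S,a+\alpha_S)\exp\big(-2Q(a,\alpha_S)-Q(\alpha_S)-U_k(a+\alpha_S)+U_k(a)\big),
$$
where $\theta$ is unchanged outside $B(z,2r_k)$.

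Let $\Pi_B$ be the projection onto gradients of functions that vanish outside $B=B(z,R_k)$. Let $G_B$ be Gaussian with covariance $\Pi_B$, and let $a^\perp:=a-\Pi_Ba$. We define
\begin{equation}\label{cond}
\E_z[Y|a]:=\frac{\E\big[Y(a^\perp+G_B)\,e^{-U_k(a^\perp+G_B)}\big]}{\E\big[e^{-U_k(a^\perp+G_B)}\big]}
\end{equation}
and
\begin{equation}\label{newp}
p_{k+1}(a(z+.)):=\chi_{k,z}(a)\;\E_z\Big[\int Y_S\,dS\,\Big|\,a\Big].
\end{equation}
The integral is over the small components without source and with center $z$, where $dS\,dz=dX$. A field that is not curl-free is first projected onto the gradients in $L^2(B(z,2R_k))$. This defines $U_{k+1}$.

If $z$ is an effective source, we define $o_{k+1}$ by the right hand side of \eqref{newp}. Now the integral is over the small components with center $z$ that contain at least one dislocation or mark.

Let $\tilde W_k$ arise from $W_k$ by two changes. The factor of each isolated component that contains a dislocation or mark is multiplied by $1-\chi_{k,z}$, where $z$ is its center. To the factor of each isolated component that consists only of sources we add $o_{k+1}$.

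Finally, let $X$ have level $k$, and let $M_+$ and $M_-$ be sets of positive and negative marks of level $k+1$. We set
\begin{equation}\label{newW}
W_{k+1}(X\cup M_+\cup M_-):=(-1)^{|M_-|}\,\tilde W_k(X)\prod_{z\in M_+\cup M_-}p_{k+1}(a(z+.))
\end{equation}
if the following two conditions hold, and $W_{k+1}:=0$ otherwise:
\begin{enumerate}[(i)]
\item The points of $M_+$ have distance more than $10R_k$ from each other and from the sites of $X$.
\item Every point of $M_+\cup M_-$ is within distance $10R_k$ of another such point or of a site of $X$.
\end{enumerate}
All these modifications have range less than $r_{k+1}$, so $W_{k+1}$ again has the product structure. Neither $p_{k+1}$ nor $o_{k+1}$ depends on $L$.

\begin{Lem}\label{Lexp}
If $U_k$ is a potential of level $k$, $o_1,\dots,o_k$ are bounded and $L\ge100r_k$, then
$$
Z_L\,\mu_L(O_x\bar O_y)=\int dX\sum_\si\int_\si W_k(X)\,e^{-Q-U_k},
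$$
where $\si$ runs over the classes of the dislocations of $X$. The same holds for $Z_L$ without sources.
\end{Lem}

We estimate $W_k$ by means of
$$
\bW_k(X):=2^{|X|}e^{-\be EN}\prod_{\text{marks}}r_j^{-K}\ \prod_{j<k}\prod_z1_{\{\Phi_{j,z}\ge t_j\}} .
$$
In the first product $j$ is the level of the mark. In the last product $z$ runs over the centers of those isolated components of $X_{\le j}$ at level $j$ that contain a dislocation or mark. We set $\bW_k:=0$ if the hard core is violated. In view of (ii) we also do so if there are no sources and $X$ is a single mark of level $k$. Let $\bW_k^+$ be defined in the same way, with $E-1$ and $t_j/2$ in place of $E$ and $t_j$.

\begin{Lem}\label{Lsum}
Let $U_k$ be a potential of level $k$ and $100r_k\le L\le r_k^2$. Then
$$
\int_{X\ne\emptyset}\!dX\,\sup_\si\ e^{c\ka\||h|-\rho\|^2+\frac12L^2|v_0|^2}\int_\si\bW_k^+e^{-Q-U_k}\le e^{-L^2f_*}\cdot
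\begin{cases}r_k^{-7K/5}&\text{without sources,}\\ r_k^{-3K/5}&\text{with one or two sources.}\end{cases}
$$
\end{Lem}

The next lemma closes the recursion.

\begin{Lem}\label{Lreg}
For every $k$, $U_k$ is a potential of level $k$ and $|o_k|\le r_k^{-K/3}$. For a single source $O^{\rm pos}_x$ we have $o_k=O^{\rm pos}_x\,F_k(a(x+.))$, where $F_k$ and its first derivative are bounded by $r_k^{-K/3}$.
\end{Lem}

\paragraph{Conclusion.}
For large $L$ let $k$ be maximal with $100r_k\le L$, so that $L\le r_k^2$. The classes without dislocations are constant fields $a_\si$, which form a lattice of spacing of order $\la/L$ in $\C^2$. Their weights are
$$
Z_\si=\exp\big(-L^2((1-\ka)|v_0|^2+\ka|h|^2+\varphi_L(a_\si))\big).
$$
Let $\pi_\si:=Z_\si/\sum_{\si'}Z_{\si'}$, and let $\mu_\si$ be the law of $a_\si+G$ tilted by $e^{-U_k}$. By Lemma \ref{Lfree} we have $\sum_\si Z_\si\ge e^{-L^2f_*-C\be}$, and $\dist(a_\si,\cO_k)\le L^{-1/2}$ with $\pi$-probability tending to $1$.

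For any fixed dislocations, the pairs consisting of the mean of $h$ and of $v_0$ form a translate of the same lattice. Hence
$$
\sum_\si e^{-c\ka\||h|-\rho\|^2-\frac12L^2|v_0|^2}\le CL^4 .
$$
By Lemmas \ref{Lsum} and \ref{Lreg}, the terms with $X\ne\emptyset$ in Lemma \ref{Lexp} thus have relative size $o(L^{-3})$.

It remains to identify $W_k(\emptyset)$. Let $\hat O_x:=O_x+o_1+\dots+o_k$ be the factor of a single source. Let $i$ be the first level with $|x-y|\le10R_i$. Below this level the two sources are corrected separately, and all later corrections add up to at most $Cr_i^{-K/3}$. Since $r_i\ge r_0\vee(|x-y|/10)^{10/11}$, we obtain uniformly in $x,y$
\begin{equation}\label{final}
\Big|\mu_L(O_x\bar O_y)-\sum_\si\pi_\si\,\mu_\si\big(\hat O_x\overline{\hat O_y}\big)\Big|\le\frac{e^{-cK}}{(1+|x-y|)^3}+o(L^{-3}).
\end{equation}

Under $\mu_\si$ the variable $m*w(x)$ has mean $h$, and its variance is at most $C$ by \eqref{BL} below. If $|h|\ge0.9\la$, then $|O^{\rm or}_x|=1$ with probability at least $1-C/\be$, and $\mu_\si(|O^{\rm or}_x-O^{\rm or}_0|^2)\le C/\be$. Since $|\hat O-O|\le e^{-cK}$, property (T1) follows from \eqref{final}.

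Under $\mu_\si$ we also have $\hat O^{\rm pos}_x=e^{iq_\si\cdot x}\psi(x)$, where $q_\si$ comes from the linear part of $\theta$ and $\psi$ is a stationary field. Let $S_\si$ be the spectral measure of $\psi$.

\begin{Lem}\label{LBragg}
For all $\si$ and $2\le r\le\sqrt L$ we have $S_\si(\{|q|\le1/r\})\ge\frac14r^{-C/\be}$.
\end{Lem}

By Lemma \ref{Lfree} the limit $q_*:=|g|\lim_k\rho_k/\la$ exists, and $|q_\si|\to q_*$ in $\pi$-probability. By \eqref{final}, the atoms of $S_L$ and of $\sum_\si\pi_\si S_\si(.-q_\si)$ differ by at most $(Ce^{-cK}+o(1))L^{-2}$. The set in (T2) contains at most $CL^2/r$ atoms for large $L$. Lemma \ref{LBragg} with $2r$ in place of $r$ therefore bounds the limit inferior in (T2) from below by
$$
\tfrac14(2r)^{-C/\be}-Ce^{-cK}/r\ge\tfrac18r^{-C/\be}.
$$
This proves the theorem. \qed

\subsection{Proof of Corollary \ref{Cor1}}

We may assume $\eta<1$. Let $b\ge1_{[-1,1]}$ be smooth and supported in $[-2,2]$, and let $b_r(q):=b(r(|q|-q_*))$. By the asymptotics of the Bessel function $J_0$,
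$$
|\hat b_r(x)|\le Cr^{-1}(1+|x|)^{-1/2}(1+|x|/r)^{-3}.
$$
If the limit superior in the corollary were finite, integrating the correlation function against $\hat b_r$ would give $\limsup_L\int b_r\,dS_L=O(r^{-\eta})$ as $r\to\infty$. This contradicts (T2). \qed

\section{Proof of the lemmas}\label{S4}

\subsection{Tilted Gaussian fields}

In Sections 4.1--4.4, $U=U_k$ is a potential of level $k$, with derivatives $U',U''$. We call the integrands in Definition \ref{Dreg} the terms of $U$. The terms of $U_0$ have range $1$. They satisfy $|U_0'|\le C\ka\la$, and their second and third derivatives with respect to $m*w$ are bounded by $C\ka$. The terms $p_j$ have range $r_j$, and since $K$ is large they are smaller than $\ka^2r_j^{-1000}$.

In particular $U''$ has norm at most $C\ka$ on $L^2$ and on $L^4$. This remains true with any weight that changes by at most a factor $C(1+s)^{20}$ over distance $s$.

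Let $0\le T\le\Pi$, and let $A$ and $J$ be fixed fields. Let $\xi$ have the centered Gaussian law with covariance $T$, tilted by $e^{-U(A+\xi)-\langle J,\xi\rangle}$. Since $\|U''\|\le\frac12$, this law is uniformly log-concave. By \cite{BL,BE} we have
\begin{equation}\label{BL}
\Var F\le2\,\E\|\Pi F'\|^2\qquad\text{and}\qquad\P(F\ge\E F+t)\le e^{-t^2/4},
\end{equation}
the latter if $F$ is $1$-Lipschitz along gradients. The tilted law is stationary for
\begin{equation}\label{Lang}
d\xi=-\big(\xi+TU'(A+\xi)+TJ\big)dt+\sqrt2\,dB,
\end{equation}
where $B$ is a Brownian motion with covariance $T$. As $TU'$ is a contraction, the stationary solution is a function of the past of $B$.

Fix a real radial $\phi\in C_c^\infty(B(0,1))$. We call $\Psi_{y,s}:=D\big(\phi((.-y)/s)\big)$ and $i\Psi_{y,s}$ the shells with center $y$ and radius $s$. The sum over these two shells is suppressed in the notation. Shells have mean zero and satisfy $|\Psi_{y,s}|\le C/s$. If $\phi$ is suitably normalized, Fourier transformation shows
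$$
\Pi=\int\!\!\int_0^\infty\Psi_{y,s}\otimes\Psi_{y,s}\,\frac{ds}{s^3}\,dy .
$$
For a function $\ell$ let $T_\ell\le\Pi$ be the part of this integral with $s\le\ell(y)$. The kernel of $T_\ell$ and its gradient are bounded by $C|x-x'|^{-2}$ and $C|x-x'|^{-3}$. By the Calder\'on--Zygmund theorem $T_\ell$ is thus bounded on $L^4$, uniformly in $\ell$.

\subsection{Local equilibrium}\label{Sloc}

Fix a class, and let $\ell:=d/100$ and $J:=2\ka(h,0)$. Then $2Q(a_\si,\xi)=\langle J,\xi\rangle$ for every gradient $\xi$. For a smooth field $A$ let
$$
F(A):=-\log\E\,e^{-U(A+\xi)-\langle J,\xi\rangle},\quad\text{where $\xi$ has covariance $T_\ell$}.
$$
We partition $\T_L$ into dyadic squares $\De$ whose side $\ell_\De$ lies between $5\ell(x)$ and $15\ell(x)$ for all $x\in\De$. There are at most $C\cN$ of them. The roughness of $A$ is
$$
\cR(A):=\sum_\De\Big(\ell_\De^2\sup_\De|\nabla A|+\ell_\De^3\sup_\De|\nabla^2A|\Big)^2+\be N+\cN .
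$$

\begin{Lem}\label{Lloc}
We have
$$
\Big|F(A)-\int\varphi_L(A(y))\,dy\Big|\le C\ka^2\cR(A)+C\ka^2\be\cN+C\be N,
$$
and under the tilted law $\|\E\xi\|^2\le C\cR(A)$.
\end{Lem}

\Pf We switch on the shells in the order of their radius and compare with homogeneous models.

\emph{Step 1: coupling.} Fix $s\in[\frac1{100},\frac L{1000}]$ and let $T:=T_{\ell\wedge s}$. We use the partition into squares that belongs to $\ell\wedge s$. Let $a=A+\xi$ be the stationary solution of \eqref{Lang}. For a constant $A_0$ let $a^{A_0}=A_0+\xi^{A_0}$ be the stationary solution with $A_0,T_s,0$ in place of $A,T,J$. All solutions are driven by the same white noise in the variables $(y,s,t)$.

The homogeneous models are translation invariant. So $\E\xi^{A_0}=0$, $\E U'(a^{A_0})$ is constant, and contraction in $L^4$ gives
\begin{equation}\label{hom}
\big(\E|\xi^{A_0}(x)-\xi^{A_1}(x)|^4\big)^{1/4}\le C\ka|A_0-A_1| .
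\end{equation}
Let $\|F\|_\De:=\ell_\De^{1/2}(\E\int_\De|F|^4)^{1/4}$, let $x_\De$ be the center of $\De$, and let
\begin{gather*}
z_\De:=\|\xi-\xi^{A(x_\De)}\|_\De,\qquad\iota_\De:=1_{\{\min_\De\ell\le2s\}},\\
\gamma_\De:=\ell_\De^2\sup_\De|\nabla A|+\la\,1_{\{\De\text{ is within distance 3 of a dislocation}\}} .
\end{gather*}
By \eqref{Lang}, the difference $\xi-\xi^{A_0}$ is the sum of a Gaussian field with covariance $T_s-T$ and of the exponentially weighted time average of
$$
(T_s-T)U'(a^{A_0})-TJ-T\big(U'(a)-U'(a^{A_0})\big).
$$
We estimate these contributions in turn, with $A_0=A(x_\De)$.

A shell of $T_s-T$ that contains $x$ has radius at least $\ell(x)/2$, and there is none if $\ell(x)>2s$. Thus the Gaussian field and the first term are centered at $x$, and by \eqref{BL} their fourth moments are at most $C\ell(x)^{-4}$. They contribute at most $C\iota_\De$ to $z_\De$.

Integration by parts shows that $\langle J,\Psi_{y,s'}\rangle$ only involves $\bar\partial h$. It vanishes unless the shell meets a core, and it is $O(\ka\la s'^2)$. So $TJ$ contributes at most $C\ka\gamma_\De$.

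In the last term, $T$ is bounded on $L^4$ and couples only squares that touch. On another square $\De'$ we bound $a-a^{A_0}$ by $z_{\De'}$, by \eqref{hom}, and by the oscillation of $A$ between $\De$ and $\De'$. With the matrix $\mathsf M_{\De\De'}:=(1+\dist(\De,\De'))^{-100}$ we obtain
$$
z\le C\ka\,\mathsf M^3(z+\gamma)+C\iota .
$$
At most $C(1+u)^2$ squares lie within distance $u$ of a given square, and their sides differ from its side by at most a factor $C(1+u)$. So $\mathsf M$ is bounded on $\ell^1$ and $\ell^2$ with any weight satisfying $\varpi_\De\le C(1+\dist(\De,\De'))^{20}\varpi_{\De'}$. For small $\ka$ this gives
\begin{equation}\label{z}
\|\varpi z\|_{\ell^p}\le C\|\varpi(\ka\gamma+\iota)\|_{\ell^p},\qquad p=1,2 .
\end{equation}
For $s=L/1000$ we have $T=T_\ell$. Since $\|\E\xi\|_{L^2(\De)}\le Cz_\De$, the second assertion follows with $\varpi=1$.

\emph{Step 2: shells of radius at least $\frac1{100}$.} By Gaussian integration by parts, the $s$-derivative of the free energy with covariance $T_{\ell\wedge s}$ equals $s^{-3}\int_{\ell(y)>s}e(y,s)\,dy$. Here
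$$
e(y,s):=\tfrac12\,\E\big[\langle\Psi,U''(a)\Psi\rangle-\Theta^2\big],\qquad\Psi:=\Psi_{y,s},\quad\Theta:=\langle U'(a)+J,\Psi\rangle .
$$
Let $\tilde a:=a^{A(y)}$, and let $\tilde\Theta$ and $\tilde e(A(y),s)$ be the corresponding quantities of the homogeneous model. Then $\E\tilde\Theta=0$, and $|\tilde e|\le C\ka$ by \eqref{BL}. The shells with $s>\ell(y)$ therefore contribute at most $C\cN$ to $\int\varphi_L(A(y))\,dy$.

Now let $s\le\ell(y)$ and $B_y:=B(y,5+d(y)/2)$. All squares that meet $B_y$ have side of order $s$. We set
$$
\Xi=\Xi(y,s):=\sum_{\De\cap B_y\ne\emptyset}\big(1+|x_\De-y|/s\big)^{-5}(z_\De+\gamma_\De),
$$
so that $\|a-\tilde a\|_\De\le C(1+|x_\De-y|/s)^5\,\Xi$ for these squares. We claim that
\begin{equation}\label{e}
|e(y,s)-\tilde e(A(y),s)|\le C\Big(\ka^2\,\Xi^2+\ka\,\frac\Xi s+\Big(\frac s{\ell(y)}\Big)^4\Big).
\end{equation}

Terms of $U$ that meet the shell but are not contained in $B_y$ have range at least $d(y)/5$, and they are absorbed by the last summand. For the other terms, H\"older's inequality bounds the expected difference of the two values of $\langle\Psi,U''\Psi\rangle$ by $C\ka\,\Xi/s$. It also bounds $|\E\Theta|=|\E(\Theta-\tilde\Theta)|$ by $C\ka\,\Xi$.

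It remains to compare the variances of $\Theta$ and $\tilde\Theta$. Both are at most $C\ka^2$, so it suffices to show
\begin{equation}\label{sd}
\Var(\Theta-\tilde\Theta)^{1/2}\le C\big(\Xi/s+(s/\ell(y))^4\big).
\end{equation}
We apply the Gaussian Poincar\'e inequality to the driving noise. The derivative of $\Theta$ at time $0$ with respect to the noise of a shell $\Psi'$ of $T$ at time $-t$ is $\sqrt2\langle\Psi',\zeta_t\rangle$, where
$$
\zeta_0=U''(a_0)\Psi,\qquad\dot\zeta_t=-\zeta_t-U''(a_{-t})T\zeta_t .
$$
Let $\tilde\zeta$ be the analogue for $\tilde\Theta$. We use contraction in $L^4$ with the weight $(1+|x-y|/s)^{15}$. It shows that, for every realization of the noise, $\tilde\zeta_t$ and $T_s\tilde\zeta_t$ have weighted norm at most $Cs^{-1/2}e^{-t/2}$.

The difference $\zeta-\tilde\zeta$ solves the equation of $\zeta$, with initial value $(U''(a)-U''(\tilde a))\Psi$ and with the additional source
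$$
-\big(U''(a)-U''(\tilde a)\big)T_s\tilde\zeta+U''(a)(T_s-T)\tilde\zeta .
$$
Inside $B_y$ we estimate the first summand by the product of the $L^4$-norms of $a-\tilde a$ and $T_s\tilde\zeta$. This gives $Ce^{-t/2}\,\Xi/s$ in $L^2$, and the initial value is treated in the same way.

All remaining contributions only involve $\tilde\zeta$ at distance at least $c\,d(y)$ from $y$, unless $s\ge c\,\ell(y)$. In both cases they are at most $Ce^{-t/2}(s/\ell(y))^4$. The same bound holds for $\|(T_s-T)^{1/2}\tilde\zeta_t\|$, which accounts for the noise that is present only in the homogeneous model. Contraction in $L^2$ and integration over $t$ give \eqref{sd}, and hence \eqref{e}.

By \eqref{z} with $\varpi_\De=(\ell_\De/s)^2$ we have for $p=1,2$
$$
s^{-2}\int_{\ell(y)>s}\Xi(y,s)^p\,dy\le C\sum_\De(\ell_\De/s)^2(\gamma_\De+\iota_\De)^p .
$$
Consider a square of the partition for $\ell$, with side $l$ and with value $\gamma$. If $l\le Cs$, it contributes at most $C(l/s)^2(\gamma+1)^p$ to the right hand side. Otherwise it is subdivided, and it contributes at most $C(s/l)^2\gamma^2$ for $p=2$ and $C\gamma$ for $p=1$. All these bounds are integrable against $ds/s$. For the last one this is due to the factor $1/s$ in \eqref{e}. Using $\ka\gamma\le\ka^2\gamma^2+1$ we get
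$$
\int\!\!\int_{1/100}^{\ell(y)}|e-\tilde e|\,\frac{ds}{s^3}\,dy\le C\ka^2\cR(A)+C\cN .
$$

\emph{Step 3: the smallest shells.} For $s=\frac1{100}$ we have $T=T_s$, so \eqref{z} holds without $\iota$. We multiply $U$ and $J$ by $\tau\in[0,1]$, which does not affect the estimates above. The $\tau$-derivative of the free energy is $\E U(a)+\langle J,\E\xi\rangle$.

Since $\E\xi=-\tau T(\E U'+J)$, the bounds on $\langle J,\Psi\rangle$ from Step 1 give $|\langle J,\E\xi\rangle|\le C\be N$. The expected term of $U_0$ at $y$ differs from its homogeneous value by at most
$$
C\ka\la\big(|m*A(y)-A(y)|+\E|m*(\xi-\xi^{A(y)})(y)|\big).
$$
As $m$ is radial, the first difference is bounded in terms of $\nabla^2A$. For the second we use \eqref{hom} and \eqref{z} with $p=1$, both of which provide a factor $\ka$. The terms $p_j$ have Lipschitz constants below $\ka^2r_j^{-1000}$.

Let $\gamma'_\De$ be the bracket in the definition of $\cR(A)$. Summing over the partition for $\ell$, the total error is at most
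$$
C\be N+C\sum_\De\big(\ka\la\gamma'_\De/\ell_\De+\ka^2\la\gamma'_\De\big)\le C\ka^2\cR(A)+C\ka^2\be\cN+C\be N .
$$
Here we have used $\sum_\De\ell_\De^{-2}\le CN+CL^{-2}$. \qed

\subsection{Free energy density: Lemma \ref{Lfree}}

The torus is not rotation invariant, so we compare with a model that is. Let $100r_k\le L'\le L$. Consider a constant background $A$, $J=0$, and only those shells with
$$
|y|\le L'/10-1\quad\text{and}\quad s\le\ell(y):=(L'/10-|y|)/100 .
$$
This model does not depend on $L$, and it is covariant under both kinds of rotations.

We compare it with the homogeneous model on $\T_L$ at $y=0$, as in Section \ref{Sloc}. Now $\gamma=0$, and only one change is needed. Near and outside the circle $|y|=L'/10-1$ we use squares of constant size, and there the difference of the two fields is not in $L^4$. The terms of $U$ that meet these squares are estimated by their bounded first derivative. This amounts to setting $z_\De=\iota_\De=\la$ on them.

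For $s\le cL'$ we use \eqref{z} with $p=1$ and $\varpi_\De=(\ell_\De/s)^2(1+|x_\De|/s)^{-5}$. This gives $\Xi(0,s)\le C\la(s/L')^3$, so the difference in \eqref{e} is at most $C\ka^2\be(s/L')^3$. For larger $s$ we use $|\tilde e|\le C\ka$. In Step 3 the expected terms at $0$ differ by at most $C\ka\be L'^{-3}$.

Integrating, we see that $\varphi_L(A)$ is within $C\ka^2\be L'^{-2}$ of a quantity that is independent of $L$ and invariant under \eqref{rot}. So $\varphi:=\lim_L\varphi_L$ exists and is invariant, and \eqref{f1} holds for $f:=\ka|w|^2+\varphi$.

The second derivative of $\varphi_L$ in the direction of a constant unit field $\mathbf e$ is
\begin{equation}\label{hess}
L^{-2}\big(\E\langle\mathbf e,U''\mathbf e\rangle-\Var\langle U',\mathbf e\rangle\big).
\end{equation}
The first part is $O(\ka)$, and the second is $O(\ka^2)$ by \eqref{BL}. Thus $\nabla f$ is $C\ka$-Lipschitz. Combining the two rotations gives $f(w,v)=f(w,e^{2\pi i/3}v)$. So the $v$-derivative vanishes at $v=0$, and $|f(w,v)-f(w,0)|\le C\ka|v|^2$.

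It remains to study the radial function $f(w,0)$. Since $G$ has spatial mean zero, $|U_0(A+G)-U_0(A)|\le C\ka\|m*G\|^2$. Hence
$$
\big|f(w,0)-\ka|w|^2+2\ka\be\,n(w/\la)\big|\le C\ka .
$$
We also have $|u|^2-2n(u)+1\ge\frac12(|u|-1)^2$, and the left hand side vanishes for $|u|=1$. So $f(.,0)$ attains its minimum at a radius $\rho$ with $|\rho-\la|\le C$, and the lower bound in \eqref{f2} holds for $|w|\notin[\la/2,2\la]$.

Inside this interval let $\mathbf e$ be the radial direction. The radial second derivative of $n$ vanishes there, and $m*\xi$ has bounded variance. So the first part of \eqref{hess} is $O(\ka/\la+\ka^2)$. The radial second derivative of $f$ is therefore at least $2\ka-C\ka^2\ge\ka$, which proves \eqref{f2}.

Finally, the functions $f$ that belong to $U_j$ and $U_k$ differ by at most $2r_{j+1}^{-K}$. By \eqref{f2} this gives $|\rho_j-\rho_k|\le r_j^{-2}$. \qed

\subsection{Weight of a class: Lemma \ref{Lclass}}

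We first show that for $h$ holomorphic in $B(x,s)$ and $j=1,2$
\begin{equation}\label{rigid}
s^{j+1}\sup_{B(x,s/2)}|\nabla^jh|\le C\big\||h|-\rho\big\|_{L^2(B(x,s))}.
\end{equation}
By scaling let $s=1$, and let $\epsilon$ be the norm on the right. If $\epsilon\ge c\rho$, then $\|h\|_{L^2}\le C\epsilon$, and Cauchy's estimate applies. Otherwise we test $\Delta|h|^2=4|h'|^2$ against a cutoff function and get $\|h'\|^2_{L^2(B(x,0.9))}\le C\epsilon\rho$. So on $B(x,0.8)$ the function $h$ is within $\rho/4$ of a constant of modulus $\rho$. There $\log(h/\rho)$ is holomorphic, and its real part has $L^2$-norm at most $C\epsilon/\rho$. This implies \eqref{rigid}.

We write $G=G_c+\xi$ with independent parts of covariance $\Pi-T_\ell$ and $T_\ell$. Let $G_c=(w_c,v_c)$, $A:=a_\si+G_c$ and
$$
\mathcal Q:=\sum_{j=0}^4\|\ell^j\nabla^jG_c\|^2 .
$$
The shells of $G_c$ that contain $x$ have radius $s\ge\ell(x)/2$, so $\E\mathcal Q\le C\cN$. As a quadratic form in the white noise of the shells, $\mathcal Q$ has bounded norm. For $j=0$ this is $\Pi\le1$. For $j\ge1$ the dyadic radii can be summed because of the factor $(\ell/s)^j$. Hence for small $\ka$
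\begin{equation}\label{coarse}
\E\,e^{C\ka\mathcal Q}\le e^{C\cN}.
\end{equation}

Next we bound $\cR(A)$. For $h$ we use \eqref{rigid} away from the cores. Near the cores we use $\|\nabla^jh\|^2\le C\|\nabla^{j-1}\bar\partial h\|^2\le C\be N$ for $1\le j\le4$. Together with Sobolev's inequality this gives
\begin{equation}\label{R}
\cR(A)\le C\big(\||h|-\rho\|^2+\be N+\cN+\mathcal Q\big).
\end{equation}

Given $G_c$, the integral over $\xi$ in the lemma equals
\begin{equation}\label{given}
\exp\big(-(1-\ka)L^2|v_0|^2-\ka\|h+w_c\|^2+\ka\|w_c\|^2-F(A)\big)\cdot\P\big(\forall i:\Phi_i\ge t_{j_i}/2\big).
\end{equation}
Here $\Phi_i:=\Phi_{j_i,x_i}$, and $\P$ is the tilted law of $\xi$. We apply Lemmas \ref{Lloc} and \ref{Lfree}, the estimate \eqref{R}, and $(|h+w_c|-\rho)^2\ge\frac12(|h|-\rho)^2-|w_c|^2$. This bounds the exponent by
$$
-L^2f_*-(c\ka-C\ka^2)\||h|-\rho\|^2-(1-C\ka)L^2|v_0|^2+C\ka\mathcal Q+C\ka^2\be\cN+C\be N .
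$$

By \eqref{H}, each $\Phi_i$ is $C$-Lipschitz with respect to the $L^2$-norm on its annulus, and the annuli are disjoint. We apply \eqref{BL} to $\sum_i(t_{j_i}/2-\E\Phi_i)_+\Phi_i$. The probability in \eqref{given} is then at most
$$
\exp\Big(-c\sum_i(t_{j_i}/2-\E\Phi_i)_+^2\Big)\le\exp\Big(-\ka^2\sum_i\big(t_{j_i}^2/8-(\E\Phi_i)^2\big)\Big).
$$

On an annulus $\cA$ of radius $R=R_{j_i}$, \eqref{H} and \eqref{BL} give $\E\|H(\xi-\E\xi)\|_\omega^2\le CR^{1/100}$. On $\cA$ we have $\ell\ge cR$, and $R|\rho_{j_i}-\rho|\le1$. So Poincar\'e's inequality on $\cA$ shows
$$
(\E\Phi_i)^2\le CR^{1/100}+C\int_\cA\dist(A,\cO_k)^2+\ell^2|\nabla A|^2+|\E\xi|^2 .
$$
The first summand is at most $t_{j_i}^2/16$. By Lemma \ref{Lloc} the integrals add up to at most $C(\||h|-\rho\|^2+L^2|v_0|^2+\mathcal Q+\cR(A))$. Because of the factor $\ka^2$, they are absorbed by the exponent above. Integrating over $G_c$ with \eqref{coarse} proves the lemma. \qed

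\subsection{The expansion: Lemma \ref{Lexp}}\label{Sexp}

We first construct $\alpha_S$. Let $r:=r_k$ and $m_r:=r^{-2}m(./r)$. For each dislocation $(x_j,b_j)$ of $S$ we take the rotationally symmetric form with curl $b_j(m-m_r)(.-x_j)$. It is supported in $B(x_j,r)$ and bounded by $C\la/(1+|.-x_j|)$.

We add the form with curl $b_j(m_r(.-x_j)-m_r(.-z))$ that is obtained by moving $m_r$ along the segment from $x_j$ to the center $z$. It is bounded by $C\la/r$. Since $\sum_jb_j=0$, the sum over $j$ has the required curl, and it satisfies \eqref{alpha}.

The lemma is trivial for $k=0$. Suppose that it holds for $k$. For every isolated component $S$ that contains a dislocation or mark we insert $1=\chi_{k,z}+(1-\chi_{k,z})$, and we consider a term with $\chi_{k,z}$.

Adding $\alpha_S$ is a bijection from the classes without $S$ to the classes with $S$. It changes neither $\chi_{k,z}$ nor the factors of the other components. We may therefore delete the points of $S$ and insert the factor $Y_S$ instead.

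The field is now curl-free in $B=B(z,R_k)$. For $u$ supported in $B$, integration by parts gives $\langle w,\partial u\rangle=\langle v,\bar\partial u\rangle$. Hence $2Q(a^\perp,Du)=\langle a^\perp,Du\rangle=0$, and \eqref{cond} is the conditional expectation given $a^\perp$. All other factors are functions of $a^\perp$, so we may replace $Y_S$ by $\E_z[Y_S|a]$. This can be done for all the chosen components in turn, since their centers are $10R_k$ apart.

Whether the other components are isolated depends on $S$ only through its center. We can thus integrate over $S$ with the center fixed. This produces $o_{k+1}$ at a source, and a positive mark with weight $p_{k+1}$ otherwise. The positive marks satisfy (i), so they do not affect which of the remaining components are isolated. We arrive at the weight $\tilde W_k(X)\prod_{M_+}p_{k+1}$, subject to (i).

Finally we write
$$
e^{-U_k}=e^{-U_{k+1}}\exp\Big(-\int p_{k+1}\Big)=e^{-U_{k+1}}\int dM_-\prod_{M_-}(-p_{k+1}).
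$$
Fix the set $M_+\cup M_-$ and sum over the signs. If a point violates (ii), both of its signs are compatible with (i), and the two terms cancel. What remains is \eqref{newW}. All sums and integrals converge absolutely by Lemma \ref{Lclass}. \qed

\subsection{Energy and entropy: Lemma \ref{Lsum}}

Let $j<k$. We call a nonempty subset of $X_{\le j}$ \emph{detached at level $j$} if the following two conditions hold:
\begin{itemize}
\item It has diameter at most $r_j$, or it lies within distance $r_j$ of an effective source, which is then counted as part of it.
\item It has distance more than $11R_j$ from the rest of $X_{\le j}$ and from the other effective sources.
\end{itemize}
Let $I_j$ be the number of these sets, let $M_j$ be the number of marks of level $j$, and let
$$
\cG:=10KN\log r_0+K\sum_{j=1}^kM_j\log r_j+K\sum_{j=0}^{k-1}I_j\log r_j .
$$

\emph{Energy.} A neutral detached set is an isolated component, so it comes with an indicator in $\bW_k^+$. The corresponding annuli are disjoint and satisfy the hypotheses of Lemma \ref{Lclass}. Each of them gains $c\ka^2t_j^2\ge K\log r_j$.

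Around a charged detached set we have $|\oint h\,dz|\ge\la$ on all circles with radius $s\in[4r_j,R_j]$. This integral is at most $Cs^2\sup|\nabla h|$. By \eqref{rigid}, every dyadic annulus in this range contributes at least $c\be$ to $\||h|-\rho\|^2$. These regions are disjoint for different detached sets. So each charged set gains $c\ka\be\log r_j\ge K\log r_j$, even if we spend only half of the term $c\ka\||h|-\rho\|^2$.

If $E_0$ is large, Lemma \ref{Lclass} thus bounds the integrand in the lemma by
\begin{equation}\label{energy}
2^{|X|}\exp\big(-L^2f_*-\cG+C\ka^2\be\cN\big).
\end{equation}

\emph{Counting.} Consider the points of $X_{\le j}$ at distance more than $r_j$ from the effective sources. Let $u_j$ be the minimal number of discs of radius $r_j/2$ that cover them. Each disc of a minimal cover is of one of three kinds:
\begin{itemize}
\item It is within distance $13R_j$ of an effective source. Then its points need not be covered at level $j+1$.
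\item It is within distance $12R_j$ of another disc. A graph without isolated vertices has a dominating set with at most half of its vertices. So at level $j+1$ half as many discs suffice for those of this kind.
\item Its points form a detached set.
\end{itemize}
Hence $u_{j+1}\le(u_j+I_j)/2+M_{j+1}$. For $m_j:=u_j\log r_j$ this reads
\begin{equation}\label{rec}
m_{j+1}\le\tfrac35(m_j+I_j\log r_j)+M_{j+1}\log r_{j+1},\qquad m_0\le N\log r_0 .
\end{equation}
It follows that $\sum_jm_j\le C\cG/K$ and $Km_j\le\cG_j$. Here $\cG_j$ is the part of $\cG$ that comes from $N$, $M_1,\dots,M_j$ and $I_0,\dots,I_{j-1}$.

Let $\cM$ be the number of dyadic squares of side at least $1$ that meet $X$. On each of the $O(\log r_j)$ dyadic scales between $r_j$ and $r_j^2$, there are at most $C(u_j+2+\sum_{i>j}M_i)$ such squares. On each scale below $r_0$ there are at most $|X|$. So
$$
\cN\le C\cM\le C(\cG/K+\log r_k).
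$$
The squares that meet $X$ form a subtree of the dyadic tree, and there are at most $16^{\cM}$ such subtrees of size $\cM$. Given the subtree, the integral of $2^{|X|}e^{-\cG/100}$ over the positions and labels is at most $C^{\cM}$.

Since $\ka^2\be=\ka^{1/2}K$, all factors of the form $e^{C\ka^2\be\cM}$ are at most $\exp((\cG+K\log r_k)/100)$ for small $\ka$. By \eqref{energy} the left hand side of the lemma is thus at most
\begin{equation}\label{sumbound}
\exp\big(-L^2f_*-0.98\inf\cG+0.01K\log r_k\big),
\end{equation}
where the infimum is over the nonempty $X$ with nonzero weight.

\emph{Lower bound on $\cG$.} Suppose first that there are no sources. We claim $\cG\ge\frac32K\log r_k$. This is clear if $k=0$ or $M_k\ge2$. If $M_k=1$, then $X_{\le k-1}\ne\emptyset$, so $\cG\ge K\log r_k+Km_{k-1}\ge\frac{11}6K\log r_k$. If $M_k=0$, then \eqref{rec} gives $K\log r_k\le Km_k\le\frac35\cG$.

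With sources we claim $\cG\ge K(5/6)^2\log r_k$. This is clear if $k\le1$, or if there is a mark of level at least $k-1$. Otherwise choose $j\in\{k-2,k-1\}$ such that there is no pair of effective sources within distance $13R_j$. This is possible, since at most one level has such a pair. Either $u_j\ge1$, or all points of $X$ are within distance $r_j$ of the effective sources, in which case $I_j\ge1$. In both cases $\cG\ge K\log r_j$.

Inserting these bounds into \eqref{sumbound} proves the lemma. \qed

\subsection{The new terms: Lemma \ref{Lreg}}

Suppose that the lemma holds up to level $k$. Let $r:=r_k$, $R:=R_k$, $t:=t_k$, $U:=U_k$, and let the center be $z=0$. The construction is covariant, so $p_{k+1}$ has the required invariances. It depends on the field in $B(0,2R)$ only.

\emph{Derivatives.} The kernel of $\Pi_B$ consists of second derivatives of the Green function of the disc, and it is a Calder\'on--Zygmund kernel. So $\Pi_B$ is bounded on $L^{4/3}$, and so is the projection onto all gradients in a disc.

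Let $\bY$ be the integral $\int Y_S\,dS$ with $W_k$ replaced by $\bW_k$. We differentiate \eqref{cond} up to three times. This produces derivatives of $W_k$, of the exponent in $Y_S$, and of the terms of $U$ that meet $B$. The last two are bounded by $(\be R)^C(1+N)$, uniformly in the field.

The weight $W_k$ is a product of at most $C(k+1)(|S|+1)$ factors of the form $p_j$, $1-\chi_{j,z'}$, or the factor of a source. A factor $1-\chi_{j,z'}$ vanishes with its derivatives unless $\Phi_{j,z'}\ge t_j$. Powers of $|S|$ are absorbed by the factor $2^{|S|}$ in $\bW_k$. Hence $p_{k+1}$ and its first three derivatives are bounded by
\begin{equation}\label{der}
(\be R)^C\sup\big\{\E_0[\bY|a]:\Phi_{k,0}(a)\le2t\big\}.
\end{equation}
The corresponding bound holds for $o_{k+1}$. For a single source $O^{\rm pos}_0$, adding a constant to $\theta$ multiplies $o_{k+1}$ and $O^{\rm pos}_0$ by the same phase. This gives the form $O^{\rm pos}_0F_{k+1}$, and the bound also holds for the first derivative of $F_{k+1}$.

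\emph{Changing the boundary values.} Let $\Phi_{k,0}(a)\le2t$, with minimizer $A_0\in\cO_k$. Let $\tilde a$ be another curl-free field with $\|H\tilde a-A_0\|_\omega\le t$. In $B$ we have $a^\perp=Ha$ and $\tilde a^\perp=H\tilde a$. We realize the two laws in \eqref{cond} as stationary solutions of \eqref{Lang} with $T=\Pi_B$ and the same noise. The difference of the two fluctuation fields is then the exponentially weighted time average of $\Pi_B$ applied to the difference of the two values of $U'$.

The weight $\omega$ belongs to the Muckenhoupt class $A_2$, uniformly in $r$ and $R$. So $\Pi_B$ is bounded on $L^2(B,\omega)$ by \cite{CF}. The terms of $U$ contained in $B(0,R-1)$ have a $C\ka$-Lipschitz gradient in this norm. For the other terms we use that their gradient is bounded, and they contribute at most $C\la R^{1/200}\le Ct$. By contraction, the two coupled fields a.s.\ differ by at most $Ct$ in $\|.\|_\omega$.

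On $B(0,5r)$ we have $\omega\ge c(R/r)^{1.99}$. There the fields thus differ in $L^2$ by at most
$$
Ct\,(r/R)^{0.995}\le\la r^{-1/20}.
$$
The gradient of the exponent in $Y_S$ is supported in $B(0,5r)$ and has norm at most $C\|\alpha_S\|$. By \eqref{alpha} this exponent changes by at most $\be N$. By \eqref{H} each $\Phi_{j,z'}$ with $j<k$ changes by at most $t_j/2$. Defining $\bY^+$ in terms of $\bW_k^+$, we conclude that
$$
\E_0[\bY|a]\le\E_0[\bY^+|\tilde a].
$$

Now let $\tilde a$ have the law of $A_0+G$ tilted by $e^{-U}$, on the torus of side $L:=1000R$. Its mean is $A_0$. By \eqref{H} and \eqref{BL}, the condition $\|H\tilde a-A_0\|_\omega\le t$ holds with probability at least $\frac12$. Therefore $\E_0[\bY|a]\le2\,\E\bY^+(\tilde a)$.

Undoing the shift by $\alpha_S$, we see that $\E\bY^+(\tilde a)$ equals
$$
\int dS\int_{\si(S)}\bW_k^+(S)\,e^{-Q-U}\Big/\exp\big(-L^2(\ka\rho^2+\varphi_L(A_0))\big),
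$$
where $\si(S)$ is the class of $A_0+\alpha_S$. By Lemma \ref{Lfree} the denominator is at least $e^{-L^2f_*-C\ka^2\be}$. Without sources the numerator does not depend on the center, so it is at most its integral over all centers. Thus Lemma \ref{Lsum} applies in all cases. It bounds \eqref{der} by
$$
(\be R)^Ce^{C\ka^2\be}r^{-7K/5}\le r^{-6K/5}=r_{k+1}^{-K}
$$
without sources, and by $(\be R)^Ce^{C\ka^2\be}r^{-3K/5}\le r^{-2K/5}=r_{k+1}^{-K/3}$ with sources. \qed

\subsection{The power law: Lemma \ref{LBragg}}

Under $\mu_\si$ we write $a=a_\si+Du$, where $u$ includes the uniformly distributed constant. With $g':=g/\la$ and Lemma \ref{Lreg},
$$
\psi(x)=e^{ig'\cdot(m*u)(x)}F(a(x+.)),\qquad F:=1+\sum_jF_j .
$$
Let $\vartheta_r$ be the periodic heat kernel with $\hat\vartheta_r(q)=e^{-r^2|q|^2/2}$, and for $r\le L$ let
$$
M(r):=\E|\vartheta_r*\psi|^2=\int e^{-r^2|q|^2}dS_\si,\qquad M^*(r):=\int\frac{dS_\si}{1+r^2|q|^2}=\int_0^\infty e^{-t}M(r\sqrt t)\,dt .
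$$
We have $M\le2$. By \eqref{BL}, $\E|\psi(x)-\psi(0)|^2\le C(1+|x|^2)/\be$, so $M(1)\ge\frac12$. We claim that for $1\le r\le L$
\begin{equation}\label{ode}
-rM'(r)=2\,\E|r\nabla\vartheta_r*\psi|^2\le\frac C\be\big(M^*(r)+r^{-2}\big).
\end{equation}

Let $\bar u:=g'\cdot(\vartheta_r*u)$ and $\Lambda:=(r\nabla\vartheta_r*\psi)(0)\,e^{-i\bar u(0)}$. Then $\Lambda$ is a function of $Du$, and we have to estimate $\E|\Lambda|^2$.

The field $(\vartheta_r*\psi)e^{-i\bar u}$ is stationary, so its gradient has mean zero. Hence
$$
|\E\Lambda|^2\le\E|r\nabla\bar u|^2\;M(r)\le CM(r)/\be,
$$
by \eqref{BL} and $|g'|^2\le C/\be$.

For the variance let $\vartheta'(x):=r\nabla\vartheta_r(-x)$. Up to a phase, the derivative of $\Lambda$ in the direction $D\zeta$ is the sum of two parts. The part that comes from $F$ is at most
$$
\sum_jr_j^{3-K/3}\,\|\vartheta'\|\,\|D\zeta\|\le C\|D\zeta\|/(\la r).
$$
The other part is $\int\nu\,g'\cdot\zeta$, where
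$$
\nu:=m*(\vartheta'\psi)-\vartheta_r\int\vartheta'\psi .
$$
This function has total mass zero. So the second part is at most $C\la^{-1}\|D\zeta\|\,\big(L^{-2}\sum_{p\ne0}|\hat\nu(p)|^2/|p|^2\big)^{1/2}$. By the spectral representation of $\psi$,
\begin{align*}
\E|\hat\nu(p)|^2&=\int\big|\hat m(p)\hat\vartheta'(p-q)-\hat\vartheta_r(p)\hat\vartheta'(-q)\big|^2S_\si(dq)\\
&\le C\big(1\wedge r^2|p|^2\big)\int\big(e^{-cr^2|p-q|^2}+e^{-cr^2(|p|^2+|q|^2)}\big)S_\si(dq).
\end{align*}
Summing over $p$ gives $L^{-2}\sum_{p\ne0}\E|\hat\nu(p)|^2/|p|^2\le CM^*(r)$. Now \eqref{BL} proves \eqref{ode}.

Suppose that $\sqrt s\,M(s)$ is nondecreasing on $[1,r]$. Then $r^{-2}\le2M(r)$, and $M(r\sqrt t)\le t^{-1/4}M(r)$ for $r^{-2}\le t\le1$. Since $M$ is decreasing and bounded, it follows that $M^*(r)\le CM(r)$. So \eqref{ode} gives
$$
-rM'(r)\le\frac C\be M(r)<\frac12M(r),
$$
and the monotonicity extends beyond $r$. The last estimate therefore holds on all of $[1,L]$, and $M(r)\ge\frac12r^{-C/\be}$. For $2\le r\le\sqrt L$ we conclude that
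$$
S_\si(\{|q|\le1/r\})\ge M(r^2)-2e^{-r^2}\ge\tfrac14r^{-2C/\be}.
$$
This finishes the proof. \qed

\end{document}
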